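# Simple Auctions for Many Budget-Constrained Buyers, Without Hazard Rate Assumptions

Claude

*Autonomous unpublished manuscript*

## Abstract

Bhattacharya, Goel, Gollapudi and Munagala showed that sequential posted prices earn a constant fraction of the optimal revenue from buyers with demand constraints, public budgets, and independent item values with monotone hazard rates. Without the hazard rate condition their guarantee is logarithmic.

We obtain a factor of 20 for arbitrary independent value distributions, arbitrary downward-closed demand constraints, and private budgets with arbitrary distributions independent of the values. For XOS valuations the factor is 40. The benchmark is the optimal Bayesian incentive compatible mechanism. Our mechanism visits the buyers in any given order and sells lotteries at a fixed tariff, consisting of an entry fee and one convex price schedule per item. This answers two questions of Cheng, Gravin, Munagala and Wang.

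For public budgets, deterministic item prices with entry fees are a 34-approximation to the optimal ex-post truthful mechanism (50 for XOS). Even without budgets, our results improve the factors 70 and 268 of Cai and Zhao to 20 and 40.

## 1. Introduction

### 1.1 Model

There are $n$ buyers and a set $M=\{1,\dots,m\}$ of indivisible items. Buyer $i$ has a private type $(t_i,b_i)$, where $t_i=(t_{i1},\dots,t_{im})$ and $b_i\ge0$ is her budget. All the $t_{ij}$ and $b_i$ are independent, with known distributions of finite support. A budget is *public* if its distribution is a point mass.

Her value $v_i(t_i,T)$ for a set $T$ depends only on $(t_{ij})_{j\in T}$. Her utility is value minus payment if the payment is at most $b_i$, and $-\infty$ otherwise. Let $L\ge1$ bound all single-item values. We consider three classes of valuations, each containing the next.

* **XOS:** $v_i(t_i,\cdot)$ is a maximum of nonnegative additive functions.
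* **Constrained additive:** $t_{ij}\ge 0$, and $v_i(t_i,T)=\max\{\sum_{j\in U}t_{ij}:U\subseteq T,\ U\in\mathcal F_i\}$ for a known downward-closed family $\mathcal F_i$.
* **Demand constrained:** $\mathcal F_i$ consists of the sets of size at most $k_i$, where $k_i\ge1$. This is the class studied in [3].

Throughout, $\kappa=1$ if the buyers are constrained additive, and $\kappa=2$ otherwise.

Let $\mathrm{OPT}$ be the optimal revenue of a randomized, Bayesian incentive compatible (BIC), interim individually rational (IR) mechanism that respects budgets. For public budgets, let $\mathrm{OPT}_{\rm ep}$ be the optimal revenue of an *ex-post truthful* mechanism. By this we mean a distribution over deterministic, dominant-strategy truthful, ex-post IR mechanisms that respect budgets.

A **tariff** consists of a fee $F\ge0$ and convex, nondecreasing, piecewise linear *schedules* $P_1,\dots,P_m$ on $[0,1]$, with $P_j(0)=0$. It prices a lottery over sets $T$ at

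$$F\cdot\Pr[T\ne\emptyset]+\sum_jP_j(\Pr[j\in T]).$$

A **sequential tariff mechanism** fixes one tariff per buyer in advance and visits the buyers in order. Each buyer chooses her favorite affordable lottery over the remaining items, pays its price, and receives its outcome. Ties are broken toward the higher price, and then by a fixed rule.

This mechanism never exceeds a budget. Whatever the other buyers do, truthful behavior is optimal and gives nonnegative utility, in expectation over the buyer's own lottery.

In the **deterministic** version, the schedules are linear and only sure outcomes are sold. A nonempty set then costs the fee plus its item prices. This version is ex-post truthful.

### 1.2 Previous results

**Several buyers with budgets.** The main theorem of Bhattacharya, Goel, Gollapudi and Munagala [3] concerns demand-constrained buyers with public budgets. Sequential posted prices give an $O(1)$-approximation when the values have monotone hazard rates (MHR), and an $O(\log L)$-approximation for general values in $[1,L]$.

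Their upper bound on revenue applies to BIC mechanisms that are IR ex post. This benchmark lies between $\mathrm{OPT}_{\rm ep}$ and $\mathrm{OPT}$, and can be much smaller than $\mathrm{OPT}$. For example, with one item and $n$ buyers of value $n$ and budget $1$, it equals $1$, while $\mathrm{OPT}=n$.

Constant factors are also known in single-parameter and unit-demand settings [10], and against the restricted benchmark of item pricing [1]. Feng, Hartline and Li [15] handle independent private budgets for identical items, unit demand and regular values.

When the type distributions are listed explicitly, one can compute an optimal interim IR mechanism for additive buyers [4], and a 3-approximation under ex-post IR [14]. These mechanisms are not simple, and for product distributions their input has size exponential in $m$.

**One buyer with a budget.** Cheng, Gravin, Munagala and Wang [13] consider one additive buyer with arbitrary independent values. The better of selling separately and selling the grand bundle is an 11-approximation for a public budget. It is an $O(1)$-approximation for an independent private budget whose distribution is MHR. They also show that simple mechanisms fail if the budget may be correlated with the values. They ask:

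1. Is there a simple, approximately optimal mechanism for several additive buyers, even when all have the same public budget?
2. Is there one for a single additive buyer whose private budget is independent of her values but otherwise arbitrary?

We know of no previous answer to either question.

**No budgets.** Following Chawla and Miller [11], Cai and Zhao [7] obtained factors of 70 for constrained-additive buyers and 268 for XOS buyers, using sequential prices and entry fees. These are the best factors we know of for simple mechanisms in these classes. Better factors are known in special cases, such as 8 for additive buyers [5]. The computation of such mechanisms is studied in [6].

### 1.3 New results

The positive results hold for every given order of the buyers.

**Theorem 1 (private budgets).** Some sequential tariff mechanism earns at least $\mathrm{OPT}/20$ from constrained-additive buyers, and at least $\mathrm{OPT}/40$ from XOS buyers. For one constrained-additive buyer, a tariff with only a fee or only schedules earns at least $\mathrm{OPT}/5.75$.

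This answers both questions of [13], and their common generalization.

**Theorem 2 (public budgets, no lotteries).** With public budgets, some deterministic sequential tariff mechanism earns at least $\mathrm{OPT}_{\rm ep}/34$ from constrained-additive buyers, and at least $\mathrm{OPT}_{\rm ep}/50$ from XOS buyers.

Item prices alone lose a factor $\Omega(\log L)$ against this benchmark [3]. One entry fee per buyer removes the loss.

**Theorem 3 (computation).** Suppose the buyers are demand constrained, with integer values in $[0,L]$. A randomized algorithm finds mechanisms as in Theorems 1 and 2, with expected revenue at least $\mathrm{OPT}/20-\varepsilon$ and $\mathrm{OPT}_{\rm ep}/34-\varepsilon$ respectively. The algorithm and the mechanisms run in time polynomial in $L$, $1/\varepsilon$, and the description length of the marginal distributions.

**Corollary 4 (no budgets).** Without budgets, some deterministic sequential tariff mechanism earns at least $\mathrm{OPT}/20$ from constrained-additive buyers, and at least $\mathrm{OPT}/40$ from XOS buyers.

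Neither the lotteries nor the nonlinear schedules can be removed from Theorem 1.

**Proposition 5.**

(a) There are additive buyers with equal public budgets for whom a BIC, ex-post IR mechanism earns $\Omega(\log L)\cdot\mathrm{OPT}_{\rm ep}$.

(b) For every $K$, there is an instance with one item and one buyer with a private budget in which $\mathrm{OPT}\ge K$, but every tariff with at most $s$ slopes earns at most $6s$.

Part (a) shows that, against the benchmark of [3], their logarithmic factor cannot be improved by any ex-post truthful mechanism. Part (b) is a counterpart, in our model, of menu-size lower bounds of Carbajal and Mu'alem [9].

### 1.4 Approach and credit

We give each buyer a vector $c$ of *base prices*. We split her payment in the optimal mechanism into the base price of what she receives and an excess.

For every $c$, a tariff with prices at least $c$ recovers a constant fraction of the excess, provided each item is still available with probability at least $8/9$ (Sections 2–4). We then adjust $c$ using the buyer's actual demand under these tariffs. This keeps the items available and recovers the base-price part as well (Section 5). Because it uses actual demand, the adjustment needs no description of how a budget makes a buyer substitute between items.

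We use several known ideas:

* the ex-ante relaxation [1, 11];
* selling access to items priced at cost [8];
* the marginal mechanism argument of Hart and Nisan [16];
* discounting prices to repair approximate incentives, as in [19];
* the stopping argument of Hoffmann-Jørgensen [17], a version of which appears in [13];
* online gradient steps [20].

Nonlinear pricing of one item under a private budget goes back to Che and Gale [12]. Online learning is used to compute auctions in [2], and to train item prices for welfare in [18].

## 2. One buyer: notation and the one-item problem

In Sections 2–4 we fix a buyer and drop the index $i$. We often write $v(T)$ for $v(t,T)$.

A *single-buyer mechanism* assigns to each type a random set $T(t,b)$ and a payment $p(t,b)\le b$, such that

$$\mathbb E\,v(t,T(t,b))-p(t,b)\ \ge\ \max\{0,\ \mathbb E\,v(t,T(t',b'))-p(t',b')\}$$

for all $t'$ and all $b'\le b$ in the supports. Write $x_j(t,b)=\Pr[j\in T(t,b)]$. A buyer's interim rule in any mechanism allowed in the definition of $\mathrm{OPT}$ is a single-buyer mechanism.

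Fix base prices $c\in\mathbb R_{\ge0}^m$, and write $c(T)=\sum_{j\in T}c_j$. Fix also a nonempty downward-closed family $\mathcal K$ of sets. It will consist of all sets, except in the proof of Lemma 5. Define

$$w(S)=\max_{T\subseteq S,\ T\in\mathcal K}\big(v(T)-c(T)\big),\qquad W=w(M),\qquad z_j=w(\{j\}).$$

The function $w$ is nonnegative and monotone, and $w(S)$ depends only on $(t_j)_{j\in S}$.

**Lemma 1.** For every $t$ and $S$, there is a nonnegative additive function $a\le w$ with $a(S)=w(S)$. In particular, $w$ is subadditive.

*Proof.* Let $T$ attain $w(S)$. Let $g\le v$ be additive with $g(T)=v(T)$. Put $a_j=(g_j-c_j)^+$ for $j\in T$, and $a_j=0$ otherwise.

For any $U$, the set $U'=\{j\in U:a_j>0\}$ is a subset of $T$, so it lies in $\mathcal K$. Hence $w(U)\ge g(U')-c(U')=a(U)$. Also $a(S)\ge g(T)-c(T)=w(S)$. ∎

Let $\tau\in[0,L]$ be a median of $\max_jz_j$, so that

$$\Pr[\max_j z_j\le\tau]\ge\tfrac12,\qquad \Pr[\max_j z_j\ge\tau]\ge\tfrac12.$$

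Call item $j$ *high* if $z_j>\tau$. In that case $\{j\}\in\mathcal K$ and $z_j=v(\{j\})-c_j$. Put

$$h(y)=\mathbb E_b\min(b,y),\qquad B=\max_{F\ge0}\ h(F)\Pr[W\ge F],$$

and let $F^*$ attain this maximum. The function $h$ is concave and nondecreasing with $h(0)=0$, so it is subadditive.

Fix an item $j$, and let $\zeta_1<\dots<\zeta_K$ be the possible values of $z_j$ above $\tau$. A *one-item mechanism* is a family of pairs $(\xi_k(b),\rho_k(b))\in[0,1]\times\mathbb R$ such that

$$u_k(b):=\zeta_k\xi_k(b)-\rho_k(b)\ \ge\ \max\{0,\ \zeta_k\xi_l(b')-\rho_l(b')\}\quad\text{for all }k,l\text{ and }b'\le b. \tag{1}$$

Its payments may be negative or exceed the budget. Define

$$A_j=\sup\ \sum_k\Pr[z_j=\zeta_k]\ \mathbb E_b\min\big(b,\rho_k(b)^+\big),\qquad A=\sum_jA_j,$$

where the supremum is over one-item mechanisms. Define $A_j^{\rm det}$ and $A^{\rm det}$ in the same way, with every $\xi_k(b)$ restricted to $\{0,1\}$.

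The next lemma shows that one convex schedule, common to all budgets, does as well as any one-item mechanism.

**Lemma 2.** For every one-item mechanism there are lengths $\ell_1,\dots,\ell_K\ge0$ with $\sum_l\ell_l\le1$ such that, for every $k$,

$$\mathbb E_b\min\big(b,\rho_k(b)^+\big)\le h(D_k),\qquad\text{where } D_k=\sum_{l\le k}\zeta_l\ell_l .$$

*Proof.* For $y\ge0$ define

$$G_b(y)=\min\Big\{1,\ \min_l\frac{u_l(b)+y}{\zeta_l}\Big\}.$$

This function takes values in $[0,1]$ and is concave in $y$. By (1), it is nondecreasing in $b$. Its right derivative $G_b'(y)$ belongs to $\{0,1/\zeta_1,\dots,1/\zeta_K\}$.

Suppose $\rho_k(b)>0$. At $y=\rho_k(b)$, every term in the minimum is at least $\xi_k(b)$ by (1), and the term $l=k$ equals $\xi_k(b)$. So the line with index $k$ lies above $G_b$ and touches it at that point. By concavity,

$$0\le y<\rho_k(b)\quad\Longrightarrow\quad G_b'(y)\ge1/\zeta_k. \tag{2}$$

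Let $\beta_1<\dots<\beta_R$ be the positive budgets in the support, and let $\beta_0=0$. If there are none, the lemma is trivial. For $0\le y<\beta_R$ put

$$\sigma_l(y)=\Pr[G_b'(y)=1/\zeta_l\mid b>y],\qquad \ell_l=\frac1{\zeta_l}\int_0^{\beta_R}\sigma_l(y)\,dy.$$

Let $H_r=\mathbb E[G_b(\beta_r)\mid b\ge\beta_r]$. Monotonicity in $b$ gives $\mathbb E[G_b(\beta_{r-1})\mid b\ge\beta_r]\ge H_{r-1}$. Therefore

$$
\begin{aligned}
\sum_l\ell_l&=\int_0^{\beta_R}\mathbb E[G_b'(y)\mid b>y]\,dy
=\sum_{r=1}^R\mathbb E[G_b(\beta_r)-G_b(\beta_{r-1})\mid b\ge\beta_r]\\
&\le\sum_{r=1}^R(H_r-H_{r-1})\le1.
\end{aligned}
$$

The function $\sum_{l\le k}\sigma_l$ takes values in $[0,1]$ and has integral $D_k$. Using (2), and then the fact that $\Pr[b>y]$ is nonincreasing, we get

$$
\begin{aligned}
\mathbb E_b\min(b,\rho_k(b)^+)&=\int_0^{\beta_R}\Pr[b>y,\ \rho_k(b)>y]\,dy\\
&\le\int_0^{\beta_R}\Pr[b>y]\sum_{l\le k}\sigma_l(y)\,dy
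\ \le\ \int_0^{D_k}\Pr[b>y]\,dy=h(D_k).
\end{aligned}
$$

∎

## 3. Bounding the excess over base prices

**Lemma 3.** Every single-buyer mechanism that allocates only sets in $\mathcal K$ satisfies

$$\mathbb E\,(p-\kappa\,c\cdot x)^+\le\kappa\Big(\frac{15}4B+A\Big).$$

If the mechanism is deterministic, $A$ can be replaced by $A^{\rm det}$.

*Proof.* **Step 1: isolating one high item.** For each $j$ and each $t_{-j}$ we construct a one-item mechanism. Whenever $j$ is high, its payment $\rho^j$ at $(z_j,b)$ will satisfy

$$p\le\kappa\big(c\cdot x+w(M\setminus j)+\rho^j\big). \tag{3}$$

Put $e=\mathbb E\,v(t,T(t,b)\setminus j)$. Since $\mathcal K$ is downward closed,

$$e\le c\cdot x-c_jx_j+w(M\setminus j). \tag{4}$$

*Constrained-additive case.* We may assume that all allocated sets lie in $\mathcal F$. To see this, replace each allocated set by its best feasible subset for the reported type. Truthful utilities are unchanged, utilities from misreporting do not increase, and $c\cdot x$ does not increase.

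Fix $t_{-j}$. Each high value of $z_j$ determines $t_j=z_j+c_j$. To the report $(z_j,b)$ assign the allocation $x_j$ and the payment

$$\rho^j=p-c_jx_j-\sum_{l\ne j}t_lx_l.$$

Every true type and report with this $t_{-j}$ give the same utility as in the original mechanism, so (1) holds. Moreover $p=c_jx_j+e+\rho^j$, so (4) gives (3).

*XOS case.* Write $\pi=p-c_jx_j$. Let $O_b$ consist of $(0,0)$ and all pairs $(x_j(t',b'),\pi(t',b'))$ with $t'$ arbitrary and $b'\le b$.

For the report $(z_j,b)$, choose $(\hat x,\hat\pi)\in O_b$ maximizing $z_j\hat x-\hat\pi/2$. Allocate $\hat x$ and charge $\rho^j=\hat\pi/2$. The sets $O_b$ grow with $b$, so (1) holds.

Let $u$ be the utility of type $(t,b)$ in the original mechanism. Then

$$z_jx_j-\pi+e\ \ge\ u\ \ge\ z_j\hat x-\hat\pi\ \ge\ z_jx_j-\frac\pi2-\frac{\hat\pi}2 .$$

The first inequality uses subadditivity of $v$. The second uses monotonicity of $v$ and the incentive and participation constraints. The third uses the choice of $(\hat x,\hat\pi)$. Hence $\pi\le2e+2\rho^j$, and (4) gives (3).

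Both constructions have allocations in $\{0,1\}$ when the original mechanism is deterministic.

**Step 2: splitting the payment.** Let $Y=W$ if no item is high. Otherwise let $Y=\min_{j\text{ high}}w(M\setminus j)$. In both cases $Y\le W$.

If no item is high, individual rationality gives $p\le c\cdot x+W$. Otherwise we apply (3) to the item attaining $Y$. Since also $p\le b$, in both cases

$$(p-\kappa\,c\cdot x)^+\le\kappa\Big(\min(b,Y)+\sum_{j\text{ high}}\min\big(b,(\rho^j)^+\big)\Big).$$

Condition on $t_{-j}$ and use independence. The term for item $j$ then has expectation at most $A_j$, or at most $A_j^{\rm det}$ in the deterministic case. Since $Y$ is independent of $b$, it remains to prove $\mathbb E\,h(Y)\le15B/4$.

**Step 3: the tail of $Y$.** For $s>0$ we have

$$\Pr[h(W)>s]\le B/s. \tag{5}$$

Indeed, if this probability is positive, it equals $\Pr[W\ge F]$, where $F$ is the least support point of $W$ with $h(F)>s$. Also $h(\tau)\le2B$, because $\Pr[W\ge\tau]\ge1/2$.

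We claim that

$$\Pr[h(Y)>2s+2B]\le\Pr[h(W)>s]^2. \tag{6}$$

The set function $g=h\circ w$ is monotone and subadditive. Let $J$ be the first index with $g(\{1,\dots,J\})>s$, if there is one.

Suppose $h(Y)>2s+2B$. Then $J$ exists. If $g(\{J+1,\dots,m\})\le s$, then $g(M\setminus J)\le2s$. If $J$ is high, this gives $h(Y)\le2s$. If $J$ is not high, it gives $h(Y)\le g(M)\le2s+h(\tau)\le2s+2B$. Both conclusions contradict our supposition, so $g(\{J+1,\dots,m\})>s$.

The event $J=j$ depends only on $t_1,\dots,t_j$. It is therefore independent of the event $g(\{j+1,\dots,m\})>s$, whose probability is at most $\Pr[h(W)>s]$. Summing over $j$ proves (6).

If $B=0$, then (5) gives $h(Y)=0$. Otherwise (5) and (6) give

$$\mathbb E\,h(Y)\le B+\int_B^{8B}\frac Bs\,ds+\int_{8B}^\infty\frac{4B^2}{(s-2B)^2}\,ds=\Big(1+\ln8+\frac23\Big)B<\frac{15}4B.$$

∎

## 4. Tariffs that tolerate missing items

Call a random set $S\subseteq M$ *ample* if it is independent of the buyer's type and tariff, and $\Pr[j\notin S]\le1/9$ for every $j$. The availability of different items may be correlated arbitrarily.

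For an ample $S$ and every $t$,

$$\Pr_S\big[w(S)\ge\tfrac23W\big]\ge\tfrac23. \tag{7}$$

To see this, take $a$ from Lemma 1 with $a(M)=W$. Then $w(S)\ge W-a(M\setminus S)$ and $\mathbb E\,a(M\setminus S)\le W/9$. Markov's inequality gives (7).

We also use the following **deletion property**: a buyer never takes item $j$ if every slope of $P_j$ exceeds $v(\{j\})$. By subadditivity, deleting $j$ from her choice would lower its price by more than its value.

Say that a tariff is *above $c$* if, for every $j$, every slope of $P_j$ is at least $c_j$.

**Lemma 4.** Let $R$ and $q^*\in[0,1]^m$ be the buyer's expected payment and allocation probabilities in a mechanism attaining $\mathrm{OPT}$. For every $c$ there is a random tariff above $c$ whose expected revenue $r$ on any ample set satisfies

$$\frac{171\kappa}{16}\,r\ge R-\kappa\,c\cdot q^*.$$

*Proof.* Let $\mathcal K$ consist of all sets. Applying Lemma 3 to the interim rule gives

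$$R-\kappa\,c\cdot q^*\le\kappa(15B/4+A).$$

*The fee tariff.* Use the fee $f=\frac23F^*$ and the schedules $P_j(x)=c_jx$. We claim that the buyer pays at least $\min(b,f)$ whenever $w(S)\ge f$.

We may assume $f>0$. Then some nonempty $T\subseteq S$ has $v(T)-c(T)\ge f$. A lottery that costs less than $\min(b,f)$ leaves some budget unspent and puts positive probability on $\emptyset$. Moving a little probability from $\emptyset$ to $T$ raises the price without lowering the utility. So the buyer does not choose such a lottery, which proves the claim.

By (7) and the concavity of $h$, the revenue is at least

$$\tfrac23\Pr[W\ge F^*]\;h\big(\tfrac23F^*\big)\ge\tfrac49B.$$

*The schedule tariff.* Use no fee. For each item $j$, choose lengths $\ell\ge0$ with $\sum_l\ell_l\le1$ to maximize

$$\sum_k\Pr[z_j=\zeta_k]\,h(D_k). \tag{8}$$

By Lemma 2, the maximum is at least $A_j$. Give $P_j$ the slopes $c_j+\zeta_1,\dots,c_j+\zeta_K$ on consecutive intervals of lengths $\ell_1,\dots,\ell_K$. On the rest of $[0,1]$, give it slope $c_j+L+1$.

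Suppose that $j\in S$, that $z_j=\zeta_k$, and that no other item is high. By the deletion property, the buyer takes no other item. On the interval $[0,\ell_1+\dots+\ell_k]$, increasing her probability of receiving $j$ raises the price and does not lower her utility. So she either reaches the end of this interval or exhausts her budget. She pays at least $\min(b,D_k)$.

These events are disjoint for different pairs $(j,k)$. By independence, each has probability at least $\frac89\cdot\frac12\Pr[z_j=\zeta_k]$. Hence the revenue is at least $\frac49A$.

Use the fee tariff with probability $15/19$, and the schedule tariff otherwise. Then $r\ge\frac{16}{171}(\frac{15}4B+A)$. ∎

**Lemma 5.** Suppose budgets are public. Let $R$ and $q^*$ be the buyer's expected payment and allocation probabilities in a mechanism attaining $\mathrm{OPT}_{\rm ep}$. For every $c$ there is a distribution over deterministic tariffs above $c$ whose expected revenue $r$ on any ample set satisfies

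$$\frac{63\kappa}4\,r\ge R-2\,c\cdot q^*.$$

*Proof.* The case $b=0$ is trivial, so assume $b>0$. Let $\mathcal K=\{T:c(T)\le b/2\}$.

Fix the other buyers' types and the coins of the optimal mechanism. The buyer then faces a deterministic single-buyer mechanism. Delete its outcomes whose sets lie outside $\mathcal K$. Let the affected types choose their favorite among the remaining outcomes and $(\emptyset,0)$. The result is a deterministic single-buyer mechanism $(T',p')$ that allocates only sets in $\mathcal K$.

An affected type had $p\le b<2c(T)$, and all other types keep their outcomes. So every type satisfies $p-2c(T)\le(p'-\kappa c(T'))^+$. Applying Lemma 3 and averaging over what we fixed gives

$$R-2\,c\cdot q^*\le\kappa(15B/4+A^{\rm det}).$$

*The fee tariff.* Use the item prices $c$ and the fee $f=\min(\frac23F^*,b/2)$. If $w(S)\ge f>0$, a set attaining $w(S)$ is nonempty, is affordable, and gives nonnegative utility. The buyer therefore makes a purchase and pays at least $f$. Since $f\ge h(F^*)/2$, inequality (7) shows that the revenue is at least $B/3$.

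*The item tariff.* Consider a one-item mechanism with allocations in $\{0,1\}$. Values that do not receive the item pay at most zero. Values that receive it all pay the same amount, which is at most the least such value. Hence

$$A_j^{\rm det}\le\min(b,\gamma_j)\Pr[z_j\ge\gamma_j],$$

where $\gamma_j$ is chosen among the high values of $z_j$ to maximize the right side. Use no fee, and price item $j$ at $c_j+\min(\gamma_j,b/2)$. If $j$ is never high, price it at $c_j+L+1$.

Suppose that $j\in S$, that $z_j\ge\gamma_j$, and that no other item is high. Then $c_j\le b/2$. So item $j$ is affordable, has a positive price, and gives nonnegative utility. The buyer therefore buys some item $l$.

By the deletion property, $v(\{l\})$ is at least the price of $l$. So $l$ is an item that can be high, which implies $\{l\}\in\mathcal K$, and $z_l\ge\min(\gamma_l,b/2)$. If $l\ne j$, then $z_l\le\tau<\gamma_l$, so this minimum equals $b/2$. Whether or not $l=j$, the buyer pays at least $\frac12\min(b,\gamma_j)$.

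These events are disjoint for different $j$. The revenue is thus at least $\frac89\cdot\frac12\cdot\frac12A^{\rm det}=\frac29A^{\rm det}$.

Use the fee tariff with probability $5/7$, and the item tariff otherwise. Then $r\ge\frac4{63}(\frac{15}4B+A^{\rm det})$. ∎

In both lemmas, the tariffs depend only on $c$ and the buyer's distribution. They do not require knowledge of $R$ or $q^*$.

## 5. Choosing the base prices

Let $Q=\{q\in\mathbb R_{\ge0}^{n\times m}:\sum_iq_{ij}\le1\text{ for all }j\}$.

**Lemma 6.** Let $\alpha,\lambda\ge1$ be constants, let $q^*\in Q$, and let $R=\sum_iR_i\le nmL$. Suppose each buyer $i$ has a rule that maps every $c$ to a random tariff above $c$, whose expected revenue $r$ on any ample set satisfies

$$\alpha r\ge R_i-\lambda\,c\cdot q_i^*. \tag{9}$$

Then, for every $\varepsilon>0$, a randomized procedure outputs a sequential mechanism made of these tariffs, with expected revenue at least

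$$\frac R{\alpha+9.1\lambda}-\varepsilon.$$

The procedure uses $\mathrm{poly}(n,m,L,1/\varepsilon)$ draws from the rules and simulated purchases. It does not use $q^*$ or the $R_i$.

*Proof.* We may assume $R\ge0$. Put $d=1/9.1$ and $\Delta=1/9-d>0$. Let $\eta\in(0,1)$ be a parameter. Choose $N=\mathrm{poly}(n,m,L,1/\eta)$ so that

$$\frac{L+1}{\eta N}\le\frac\Delta{2n},\qquad nm\exp\Big(-\frac{N\Delta^2}{8n^2}\Big)\le\eta.$$

**One pass.** Given $q\in Q$, we construct a *policy* for each buyer in turn. The policy of buyer $i$ is a list $c^1,\dots,c^N$. To use it, choose a uniformly random entry and draw a tariff from her rule, independently of everything else.

To build the list, start with $c^1=0$. At step $s$, use fresh types and coins to simulate buyers $1,\dots,i-1$ under their finished policies, followed by buyer $i$ under the rule for $c^s$. Let $X^s\in\{0,1\}^m$ indicate the items that buyer $i$ receives. Update each coordinate by

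$$c^{s+1}=\big(c^s+\eta(X^s-d\,q_i)\big)^+. \tag{10}$$

By the deletion property, $X_j^s=0$ whenever $c_j^s>L$. Hence all base prices stay in $[0,L+1]$.

Let $\mu^s$ be the expectation of $X^s$ given everything before step $s$. Under the finished policies, buyer $i$ receives item $j$ with probability $\frac1N\sum_s\mu_j^s$.

Let $\bar c_i=\frac1N\sum_sc^s$, and let $\mathrm{Rev}$ be the expected revenue of the finished policies. Both are random variables determined by the pass.

**The items remain available.** Summing (10) gives

$$\frac1N\sum_sX_j^s\le d\,q_{ij}+\frac{L+1}{\eta N}.$$

By Azuma's inequality and a union bound, with probability at least $1-\eta$ we have $\frac1N\sum_s(\mu_j^s-X_j^s)\le\Delta/(2n)$ for all buyers and items.

On this event, the finished policies sell each item with total probability at most $d+\Delta=1/9$. Every buyer then faces an ample set, so (9) applies to every entry of her list. Off this event, the revenue is still nonnegative. Therefore

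$$\alpha\,\mathbb E\,\mathrm{Rev}\ge(1-\eta)R-\lambda\,\mathbb E\langle\bar c,q^*\rangle. \tag{11}$$

**The base prices are collected.** From (10),

$$\|c^{s+1}\|^2\le\|c^s\|^2+2\eta\,c^s\cdot(X^s-d\,q_i)+\eta^2m.$$

Summing over $s$ and using $c^1=0$ gives

$$\frac1N\sum_sc^s\cdot X^s\ge d\,\bar c_i\cdot q_i-\frac{\eta m}2.$$

The tariffs drawn for $c^s$ are above $c^s$, so they earn at least $c^s\cdot\mu^s$ in expectation. Also $\mathbb E[c^s\cdot\mu^s]=\mathbb E[c^s\cdot X^s]$. Summing over the buyers gives

$$\mathbb E\,\mathrm{Rev}\ge d\,\mathbb E\langle\bar c,q\rangle-\eta nm/2. \tag{12}$$

Adding $\lambda/d$ times (12) to (11) yields

$$(\alpha+9.1\lambda)\,\mathbb E\,\mathrm{Rev}\ge R-\lambda\,\mathbb E\langle\bar c,q^*-q\rangle-O(\eta nmL). \tag{13}$$

For an existence proof, one pass with $q=q^*$ is enough.

**Avoiding knowledge of $q^*$.** Run $N'=\lceil\eta^{-2}\rceil$ passes, starting from $q^{(1)}=0$. If pass $k$ uses $q^{(k)}$ and produces $\bar c^{(k)}$, let $q^{(k+1)}$ be the Euclidean projection of $q^{(k)}+\eta\bar c^{(k)}$ onto $Q$. Then

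$$\|q^{(k+1)}-q^*\|^2\le\|q^{(k)}-q^*\|^2-2\eta\langle\bar c^{(k)},q^*-q^{(k)}\rangle+\eta^2nm(L+1)^2.$$

Since $\|q^*\|^2\le m$, summing shows that on every run

$$\frac1{N'}\sum_k\langle\bar c^{(k)},q^*-q^{(k)}\rangle\le\eta nm(L+1)^2.$$

Choose a pass uniformly at random, and draw one tariff from each of its policies. Inequality (13) holds for each pass conditionally on the earlier passes. So the output has expected revenue at least $R/(\alpha+9.1\lambda)-O(\eta nmL^2)$. Taking $\eta$ to be a small enough multiple of $\varepsilon/(nmL^2)$ completes the proof. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** The allocation probabilities of an optimal mechanism lie in $Q$. By Lemma 4, we may apply Lemma 6 with $\alpha=171\kappa/16$ and $\lambda=\kappa$. Here

$$\alpha+9.1\lambda=19.7875\,\kappa<20\kappa.$$

The case $\mathrm{OPT}=0$ is trivial. Otherwise, for small $\varepsilon$, the expected revenue is at least $\mathrm{OPT}/(20\kappa)$. The tariffs are drawn independently of the actual types, so some fixed choice of tariffs earns at least this much.

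For one constrained-additive buyer, take $c=0$ and $S=M$. The arguments in Lemma 4 show that the fee $F^*$ alone earns at least $B$, and that the schedules alone earn at least $A/2$. Lemma 3 gives $\mathrm{OPT}\le\frac{15}4B+A$. So the better of the two tariffs is within a factor $\frac{15}4+2=5.75$. ∎

**Proof of Theorem 2.** By Lemma 5, we may apply Lemma 6 with $\alpha=63\kappa/4$ and $\lambda=2$. Then $\alpha+9.1\lambda$ equals $33.95$ for $\kappa=1$, and $49.7$ for $\kappa=2$. Conclude as in Theorem 1. ∎

**Proof of Theorem 3.** We must compute the buyers' choices and implement the rules of Lemmas 4 and 5.

*Choices among lotteries.* A buyer with demand $k$ may restrict herself to sets of size at most $k$. A lottery over such subsets of $S$ is described by $\theta=\Pr[T\ne\emptyset]$ and its marginals $x$. These satisfy

$$0\le x_j\le\theta\le1,\qquad \theta\le\sum_jx_j\le k\theta,\qquad x_j=0\ \text{ for } j\notin S.$$

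Conversely, every such point can be decomposed into a lottery in polynomial time, because the polytope $\{y\in[0,1]^S:1\le\sum_jy_j\le k\}$ is integral.

The price is convex and piecewise linear in $(\theta,x)$. So maximizing utility subject to the budget is a linear program. A second linear program maximizes $t\cdot x$ among the optimal solutions, which breaks ties toward the higher price.

*Choices among sets.* Dynamic programming finds the cheapest set of each size at most $k$ and each total value at most $mL$. This table gives the buyer's choice under a deterministic tariff. With prices $c$, it also gives $W$ for either choice of $\mathcal K$.

*The tariffs.* The numbers $\tau$ and $\gamma_j$ are computed directly from the marginals. Maximizing (8) is a linear program, since $h$ is concave and piecewise linear.

In place of $F^*$, use the maximizer for the empirical distribution of $N''$ fresh samples of $W$. We have $W\le mL$. So, by the Dvoretzky–Kiefer–Wolfowitz inequality, the resulting $F$ satisfies

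$$\mathbb E\big[h(F)\Pr[W\ge F]\big]\ge B-O(mL/\sqrt{N''}).$$

The revenue bounds for both fee tariffs hold for any $F$, with $h(F)\Pr[W\ge F]$ in place of $B$. Thus (9) holds with each $R_i$ reduced by $O(mL/\sqrt{N''})$. A polynomial $N''$ makes the total loss at most $\varepsilon/2$.

Now apply Lemma 6 with error $\varepsilon/2$ and rational $\eta$. Each pass adds only polynomially many bits to the numbers involved. ∎

**Proof of Corollary 4.** Give every buyer the public budget $mL$. This does not change $\mathrm{OPT}$, because interim payments are at most $mL$ and can be charged up front.

Now $h(D_k)=D_k$, so (8) is linear in $\ell$. It is maximized at zero or at a unit vector. Hence all schedules in Lemma 4 can be taken to be linear.

Utility and price are then linear in the lottery, and every option with nonnegative utility is affordable. We can therefore break the remaining ties so that each buyer chooses a sure outcome. The mechanism of Theorem 1 becomes deterministic. ∎

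## 7. Proof of Proposition 5

**(a)** Let $n=2^K$. There are $n$ additive buyers, each with public budget $n$, and items $0,1,\dots,n$. Buyer $i$ values item $0$ at $L=n^2$. She values item $i$ at $v_i\in\{1,2,4,\dots,2^K\}$, where $\Pr[v_i\ge2^k]=2^{-k}$. She values all other items at zero.

Consider the following mechanism. If buyer $i$ reports $v_i'$, give her item $i$ at price $v_i'$. Also give her item $0$ with probability $v_i'/n^2$. These probabilities sum to at most one, so this is feasible.

Her expected utility is $v_i$ for every report, so the mechanism is BIC. It respects budgets and is ex-post IR. Its revenue is $n\,\mathbb E v_i=n(1+K/2)$.

Now take any deterministic, dominant-strategy truthful, ex-post IR mechanism that respects budgets. The winner of item $0$ pays at most $n$. Fix the reports of all buyers other than $i$. Her outcomes that contain item $i$ but not item $0$ have a common price $p$, which she pays only if $v_i\ge p$. Her outcomes that contain neither item have price at most zero.

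So her outcomes without item $0$ contribute at most $\max_p p\Pr[v_i\ge p]=1$ in expectation. Hence $\mathrm{OPT}_{\rm ep}\le2n$, and the ratio is at least $(K+2)/4=\Omega(\log L)$.

**(b)** For $k=1,\dots,K$, let $\beta_k=(4K)^k$ and $\zeta_k=K\beta_k$. Let

$$\Pr[b=\beta_k]=(2K)^{-k},\qquad\Pr[v=\zeta_k]=2^{-k},$$

and put the remaining mass of each distribution at zero. Then $h(\beta_k)\ge2^k$.

Consider the schedule with slopes $\zeta_1,\dots,\zeta_K$ on intervals of length $1/K$. A buyer of value $\zeta_k$ pays at least $\min(b,\beta_k)$. So the revenue is at least $\sum_k2^{-k}h(\beta_k)\ge K$.

On the other hand,

$$h(\zeta_k)\le\sum_{l\le k}2^l+\sum_{l>k}K2^k(2K)^{k-l}\le3\cdot2^k,\qquad \Pr[v\ge\zeta_k]\le2^{1-k}.$$

Thus $h(y)\Pr[v\ge y]\le6$ for all $y\ge0$.

With one item, a fee only adds a constant to every slope. Let the resulting slopes be $y_1,\dots,y_s$. The buyer never enters a segment whose slope exceeds her value, so she pays at most $\sum_l\min(b,y_l)\mathbf 1[v\ge y_l]$. This has expectation at most $6s$. ∎
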